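\documentclass{article}
\title{Geodesic triangulations of the Brownian map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsthm,amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{con}{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\tri}{\triangle}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\maketitle

\begin{abstract}
We compute the $n$-point function of the Brownian map in geodesic
coordinates, for every $n\ge3$. Triangulate the map with $n$ typical points
as vertices, and pull each edge tight. Summed over the triangulations of a
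given type, the $3n-6$ lengths have an explicit density, which is a mixed
derivative of a product with one factor for each triangle. The case $n=3$ is
the three-point function of Bouttier and Guitter. As a consequence, the shear
coordinates of the Brownian map have exactly Lebesgue intensity, as do those
of a Weil--Petersson random surface.

The triangle factor comes from geometry in dimension five. Along any family
of non-crossing chords, the distances between boundary points of the Brownian
disk have the same joint law as the distances on a Brownian loop in $\RR^5$.
This fails as soon as two chords cross. Penalizing the area of the disk
replaces $\RR^5$ by hyperbolic space.
\end{abstract}

\section{Introduction}

The \emph{Brownian map} $(M,d)$ is the random metric sphere obtained by
Le Gall~\cite{LG13} and Miermont~\cite{M13} as the limit of large random
planar maps. It carries an area measure $\lambda$ of mass one, and it is built
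from a tree whose labels record the distances to a single point, the root. In
this work, we find exact joint laws for the lengths of many geodesics that
have no endpoint in common.

Much is known about the qualitative behaviour of geodesics.
Le Gall~\cite{LG10} describes those which end at the root. Angel, Kolesnik and
Miermont~\cite{AKM} show that these are stable when both endpoints move, and
classify the dense geodesic networks. Miller and Qian~\cite{MQ} extend
confluence to all geodesics. The dimensions of the sets of geodesic stars are
found in~\cite{MQ,LG22a}, and Mourichoux~\cite{Mou} proves that no point lies
inside all three sides of a geodesic triangle.

Exact laws are scarcer. The law of the distance between two typical points
goes back to Ambj{\o}rn and Watabiki~\cite{AW} and to Bouttier, Di Francesco
and Guitter~\cite{BDG}. In 2008, Bouttier and Guitter~\cite{BG08b} found the
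joint law of the distances between three points, by means of Miermont's
bijection~\cite{M09}. Their method uses the fact that any three points are the
centres of mutually tangent balls, which fails for four points. We extend
their formula to any number of points by a different route.

\subsection{Geodesic triangulations}

Fix $n\ge3$, and sample $p_1,\dots,p_n\in M$ independently from $\lambda$. An
\emph{arc} is a simple path which joins two of these points and avoids the
others, considered up to isotopy. Its \emph{length} is the least length of a
path homotopic to it, where paths may touch the marked points but may not be
moved across them (see Section~\ref{S_arcs}). Thus $d(p_i,p_j)$ is the length
of the shortest arc from $p_i$ to $p_j$.

Let $\Delta$ be a triangulation of the oriented sphere with vertices labelled
$1,\dots,n$. We allow multiple edges but no loops. It has $2n-4$ triangles and
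a set $E$ of $3n-6$ edges. We orient $M$ by tossing a fair coin.

\begin{defn}
A \emph{triangulation of $M$ of type $\Delta$} is the image $\tau$ of $\Delta$
under an orientation-preserving homeomorphism sending each $i$ to $p_i$, up to
isotopy. We write $\ell(\tau)\in\RR^E$ for the lengths of its arcs.
\end{defn}

When $n=3$ there is one such triangulation. When $n\ge4$ there are infinitely
many, and we sum over all of them, as in Mirzakhani's integration
formula~\cite{Mir} for hyperbolic surfaces.

For $\alpha>0$ put $\sh r=\alpha^{-1}\sinh(\alpha r)$, and for $\alpha=0$ put
$\sh r=r$. A triangle with sides $a,b,c$ has semiperimeter $s=(a+b+c)/2$ and
\emph{legs} $x=s-a$, $y=s-b$, $z=s-c$, one at each corner. Let
\[
Y_\alpha(a,b,c)=\frac{\sh x\,\sh y\,\sh z\,\sh s}{\sh a\,\sh b\,\sh c}.
\]
By Heron's formula, the numerator of $Y_0$ is the squared Euclidean area. Let
$\Lambda\subset\RR^E$ be the cone on which all legs of all triangles $\tri$ of
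$\Delta$ are positive. Let $\one_i\in\RR^E$ be the indicator of the edges at
$i$, and $\partial_i$ the derivative in the direction $\one_i$.

\begin{thm}\label{T_main}
For every $\alpha>0$ and every Borel function $f\ge0$ on $\RR^E$,
\begin{multline*}
\int_0^\infty \sigma^{n-7/2}e^{-\alpha^4\sigma/2}\,
\EE\Big[\sum_{\tau\text{ of type }\Delta}
f\big(\sigma^{1/4}\ell(\tau)\big)\Big]\,d\sigma\\
=\sqrt{8\pi}\Big(\frac23\Big)^{n-3}\int_\Lambda f(\ell)\;
\partial_1\cdots\partial_n\prod_{\tri}Y_\alpha(\ell_\tri)\,d\ell .
\end{multline*}
\end{thm}

The variable $\sigma$ is the area of the rescaled map. The left side is a
Laplace transform in $\sigma$, so the theorem determines the intensity of the
points $\ell(\tau)$ at fixed area.

We stress that Theorem~\ref{T_main} concerns non-crossing arcs. It does not
give the joint law of all $\binom n2$ distances $d(p_i,p_j)$, which remains
unknown for $n\ge4$.

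\subsection{Shear coordinates}

By confluence, a small displacement of $p_i$ changes the distances from $p_i$
to all remote points by a common amount~\cite{AKM}. It is therefore natural to
pass to the quotient
\[
V=\RR^E/\operatorname{span}(\one_1,\dots,\one_n),
\]
which has dimension $2n-6$. The class $\bar\ell\in V$ records the
\emph{shears} of $\ell$, that is, the alternating sums of the sides of the
quadrilateral around each edge. We normalize Lebesgue measure on $V$ so that
$d\ell=d\bar\ell\,dr_1\cdots dr_n$, where $r_i$ is the coordinate along
$\one_i$.

\begin{cor}\label{C_shear}
For every Borel function $f\ge0$ on $V$,
\[
\EE\Big[\sum_{\tau\text{ of type }\Delta}f\big(\bar\ell(\tau)\big)\Big]
=\frac{\sqrt{8\pi}\,(2/3)^{n-3}}{2^{5(n-2)/2}\,\Gamma(n/2-1)}
\int_V f(\bar\ell)\,d\bar\ell .
\]
\end{cor}

In particular, the expected number of triangulations whose shears are all at
most $L$ in absolute value is exactly proportional to $L^{2n-6}$, for every
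$L>0$. The same is true of a random hyperbolic sphere with $n$ cusps, since
the Weil--Petersson measure is Lebesgue measure in shear coordinates (see
Penner~\cite{Pen}). It is also reminiscent of Siegel's mean value theorem for
random lattices.

\subsection{Five dimensions}

The meaning of $Y_\alpha$ is clearest in the \emph{free Brownian disk} of
Bettinelli and Miermont~\cite{BM17}, which appears in the Brownian map as the
complement of a filled ball~\cite{LG22a}. There is no homotopy to account for
here, so our result is about actual distances.

Fix $L>0$ and $\alpha\ge0$. Let $(D,d)$ be a free Brownian disk of perimeter
$L$, with its law tilted by $e^{-\alpha^4\sigma/2}$, where $\sigma$ is its
area. Let $\xi:\RR/L\ZZ\to\partial D$ parametrize the boundary by length. Let
$\HH^5_\alpha$ be the five-dimensional hyperbolic space of curvature
$-\alpha^2$, with $\HH^5_0=\RR^5$. Let $b$ be a Brownian loop of duration $L$
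in $\HH^5_\alpha$, with generator $3/2$ times the Laplacian. A \emph{chord} is
a pair of points of $\RR/L\ZZ$. Two chords \emph{cross} if their four
endpoints are distinct and alternate around the circle.

\begin{thm}\label{T_five}
Let $\mathcal L$ be a family of chords. The processes
\[
\big(d(\xi_t,\xi_{t'})\big)_{\{t,t'\}\in\mathcal L}
\qquad\text{and}\qquad
\big(d_{\HH^5_\alpha}(b_t,b_{t'})\big)_{\{t,t'\}\in\mathcal L}
\]
have the same law if and only if no two chords of $\mathcal L$ cross.
\end{thm}

When $\alpha=0$ and all chords share an endpoint, this is Le Gall's
theorem~\cite{LG22b} that the distances from a boundary point form a
five-dimensional Bessel bridge (see also Caraceni and Curien~\cite{CC}).
Theorem~\ref{T_five} shows that the dimension persists when the base point is
allowed to move. It gives the full distance matrix of three boundary points,
and $2n-3$ of the distances between $n$ of them.

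\subsection{Wall systems}

Our key tool is an exact formula for quadrangulations. We state it in the dual
picture (see, for example, Cossarini~\cite{Cos}).

\begin{defn}
A \emph{wall system} $W$ is a finite collection of closed curves on the
sphere, in general position and avoiding the vertices of $\Delta$. Its
\emph{weight} is $g^{|W|}$, where $|W|$ is its number of crossings. For
$e\in E$, we let $\ell_e(W)$ be the least number of intersections of $W$ with
a path homotopic to $e$ in the punctured sphere.

The \emph{rank} of a connected component of $W$ is the number of its
complementary disks that contain a vertex of $\Delta$. We call $W$
\emph{reduced} if each component either has rank at least $3$ or is a simple
circle of rank $2$.
\end{defn}

A quadrangulation with $n$ marked vertices corresponds to a connected wall
system with the marked points in different regions. Its vertices are the
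regions and its faces are the crossings. We parametrize $g\in(0,1/12]$ by
$q\in(0,1]$, setting
\[
R=1+\frac3{q+1+q^{-1}},\qquad g=\frac{R-1}{3R^2},\qquad
[j]=1+q+\dots+q^{j-1}.
\]
For $j\ge0$, and for a triangle with non-negative integer legs, put
\begin{equation}\label{E_ZT}
Z_j=R^j\frac{[j+3]}{[3][j+1]},\qquad
T(a,b,c)=R^s\,\frac{[x+1][y+1][z+1][s+3]}{[3][a+1][b+1][c+1]}.
\end{equation}

\begin{thm}\label{T_exact}
The total weight of the isotopy classes of reduced wall systems $W$ with
$\ell(W)=\ell$ is
\[
P(\ell)=\prod_\tri T(\ell_\tri)\Big/\prod_{e\in E}Z_{\ell_e}
\]
if all legs of $\ell$ are non-negative integers, and is $P(\ell)=0$ otherwise.
\end{thm}

As $g\to0$, this becomes the classical parametrization of multicurves by
normal coordinates. For $n=3$ it is the formula of~\cite{BG08b}.

Geodesic bigons and triangles are counted by Bouttier and
Guitter~\cite{BG08a,BG09}, who also relate distances to orthogonal
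polynomials~\cite{BG12}. The closest work to ours is that of Bouttier, Guitter
and Miermont~\cite{BGM}, who cut a pair of pants into such pieces along
leftmost geodesics of its universal cover. For $n\ge4$, an arc can run through
a corridor twice in opposite directions, and then its leftmost geodesic may
cross itself. We therefore make no choice of geodesic. We count all of them
with signs, using the inversion formula for heaps of Cartier--Foata and
Viennot~\cite{Vie}, and show that the signed count is the Euler characteristic
of a contractible cube complex.

Planarity seems to play only a small part in this argument.

\begin{con}
Theorem~\ref{T_main} holds for the closed Brownian surface of genus
$h$~\cite{BM22}, with $\sigma^{n+(5h-7)/2}$ in place of $\sigma^{n-7/2}$ and a
suitable constant.
\end{con}

\section{Preliminaries}

In this section, we collect the known results that we use.

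\subsection{Patches}

A \emph{patch} is a planar map with an outer face, not necessarily simple,
whose other faces have degree four. It always has marked corners on its
boundary, and its weight is $g$ to the number of inner faces. Dually, it is a
system of walls in a disk, each component of which reaches the boundary. A
\emph{side} is the part of the boundary between consecutive marked corners. A
\emph{bigon} (resp.\ \emph{triangle}) is a patch with two (resp.\ three)
sides, all of which are geodesics. Sides may overlap.

The distances from a marked corner, read around the boundary, form a Dyck
path. By~\cite{BDG,BG12}, the patches with a given Dyck path have total weight
\begin{equation}\label{E_Dyck}
\prod_{\text{descents }j\to j-1}R_j,\qquad\text{where}\quad
R_j=R\,\frac{[j][j+3]}{[j+1][j+2]}.
\end{equation}

\subsection{Scaling limits}\label{S_limits}

Let $N$ be a large integer. We measure distances in units of $N$, boundary
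lengths in units of $3N^2$ edges, and areas in units of $9N^4/8$ faces. When
taking limits we always put $q=e^{-2\alpha/N}$. Then
$12g=1-\frac49\alpha^4N^{-4}+o(N^{-4})$, so that a map of area $\sigma$ is
penalized, relative to $g=1/12$, by $e^{-\alpha^4\sigma/2}+o(1)$.

\begin{enumerate}[label=(F\arabic*)]
\item The number of rooted planar quadrangulations with $k$ faces is
asymptotic to $2\pi^{-1/2}12^kk^{-5/2}$. A uniform one, with distances
multiplied by $(9/8k)^{1/4}$ and with the uniform measure on its vertices,
converges to $(M,d,\lambda)$ in the Gromov--Hausdorff--Prokhorov
sense~\cite{LG13,M13}, \cite[Theorem~7]{LG19}.

\item Turn a quadrangulation into a metric sphere by gluing an open-bottomed
unit cube onto each face. Along a subsequence, and in a suitable coupling, the
convergence in (F1) is almost surely regular in the sense of
Whyburn~\cite{M08}. Regular convergence of surfaces is realized by
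homeomorphisms~\cite{HD}. We may thus regard all the metrics as defined on one
sphere, where they converge uniformly.

\item A patch with perimeter asymptotic to $3LN^2$, chosen with probability
proportional to its weight, converges to $(D,d)$ jointly with its boundary
curve $\xi$. The limit is homeomorphic to a disk bounded by $\xi$.
See~\cite{BM17} and \cite[Theorem~4.1]{GM}.

\item A \emph{hub} is a point which lies in the relative interior of a
geodesic between each two of some three points. Almost surely $M$ has no
hub~\cite{Mou}. This property is local, and the complement of a filled ball
with its intrinsic metric is a free Brownian disk, biased by its
area~\cite{LG22a}. Hence $D$ has no hub in its interior.
\end{enumerate}

\subsection{Lengths of arcs}\label{S_arcs}

Take the universal cover of the sphere minus the marked points, and add a
point, called a \emph{cusp}, to each lift of a small punctured neighbourhood
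of a marked point. We call the result the \emph{cover}. The length of a path
in the cover is that of its projection. The length of an arc is the distance
between the two cusps joined by one of its lifts. For a quadrangulation made
into a sphere as in (F2), paths can be pushed onto the edges without becoming
longer, so this agrees with $\ell_e(W)$.

\begin{lem}\label{L_cts}
Let $d_N$ and $d$ be geodesic metrics inducing the topology of the sphere,
with $d_N\to d$ uniformly. Then the length of each arc converges.
\end{lem}

\begin{proof}
Fix $r>0$ and disjoint disks $D_i\supset B(p_i,3r)$. Given $\eps<r$, choose
$\eps'$ so that every ball of radius $3\eps'$, centred at least $\eps$ away
from the marked points, lies in a disk with no marked point.

Consider a path in the cover, of length $L$ in one of the two metrics. When it
comes within $\eps$ of some $p_i$, take the portion up to the last such time
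before it leaves $D_i$. Replace this portion by two geodesics of the other
metric through $p_i$. A cusp allows any winding, so the new portion has a lift
with the same endpoints. There are at most $2+L/r$ such portions. Cut the rest
of the path into a bounded number of pieces of length at most $\eps'$, and
replace each by a geodesic of the other metric, which is homotopic to it. The
length increases by at most $2\eps(2+L/r)+o(1)$, uniformly for bounded $L$.
The same procedure, with pieces of small diameter, shows that arcs have finite
length. Now let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Cutting along geodesics}

In this section, we prove Theorem~\ref{T_exact}. We use the following
observation throughout. If two patches are glued along geodesic sides of the
same length, then the result is a patch in which both are isometrically
embedded. Indeed, any excursion of a path into the other patch can be replaced
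by a part of the common side.

\subsection{Bigons and triangles}

By \eqref{E_Dyck}, the bigons with sides of length $j$ have weight
$R_1\cdots R_j=Z_j$. Let $A(m,j)$ be the total weight of the non-negative
paths from $0$ to $j$ with $m$ steps $\pm1$, weighted as in \eqref{E_Dyck}.
The patches bounded by an arbitrary side of length $m$ and a geodesic side of
length $j$ then have weight $A(m,j)Z_j$.

\begin{lem}\label{L_polygon}
The triangles with sides $a,b,c$ have total weight $T(a,b,c)$. More generally,
consider patches with $k\ge3$ arbitrary sides of lengths $m_1,\dots,m_k$, and
triangulate the $k$-gon formed by their corners. The patches in which the ends
of the $i$th side are at distance $\ell_i$, and the ends of each diagonal $e$
are at distance $\ell_e$, have total weight
\begin{equation}\label{E_polygon}
\prod_{i=1}^kA(m_i,\ell_i)\ \prod_\tri T(\ell_\tri)\Big/\prod_e Z_{\ell_e}.
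\end{equation}
\end{lem}

\begin{proof}
Call a side \emph{strict} if it is the only geodesic between its ends. Cut a
patch along the leftmost geodesic between two corners. This is a bijection
onto the pairs of patches in which the new side is strict in the left patch
and geodesic in the right patch, and it preserves distances in both. Apply it
first to a patch whose right boundary is a geodesic of length $j$. The right
patch is then an arbitrary bigon, so requiring a side to be strict divides the
weight by $Z_j$. This remains true under any condition on the distances
between the other boundary vertices. Cutting along the chords one at a time
now gives \eqref{E_polygon}, with the weight $T'$ of triangles in place of
$T$.

It remains to identify $T'$. Define monic polynomials by $\pi_{-1}=0$,
$\pi_0=1$ and $X\pi_j=\pi_{j+1}+R_j\pi_{j-1}$, so that
$X^m=\sum_jA(m,j)\pi_j$. Let $\phi$ be the linear form with
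$\phi(X^m)=A(m,0)$. Summing \eqref{E_polygon} for $k=3$ gives
\[
\phi(X^{m_1}X^{m_2}X^{m_3})=\sum_{a,b,c}A(m_1,a)A(m_2,b)A(m_3,c)\,T'(a,b,c).
\]
As $A$ is unitriangular, $T'(a,b,c)=\phi(\pi_a\pi_b\pi_c)$. In particular, the
$\pi_j$ are orthogonal and $\phi(\pi_c^2)=Z_c$. Up to scaling, they are the
continuous $q$-ultraspherical polynomials with parameter $\beta=q^2$. For this
parameter, Rogers' linearization formula \cite[Section~8.5]{GR} says that the
coefficient of $\pi_c$ in $\pi_a\pi_b$ is
\[
R^z\,\frac{[x+1][y+1][z+1][s+3]}{[a+1][b+1][c+3]}.
\]
Multiplying by $Z_c$, we find that $T'=T$.
\end{proof}

The sequence $[j]$ is increasing and subadditive. If $y\ge z$, then
$[s+3]\le3[c+1]$, $[y+1]\le[a+1]$ and $[z+1]\le[b+1]$. By symmetry we obtain
\begin{equation}\label{E_bounds}
R^{-s}\,T(a,b,c)\le3\big(1+\min(x,y,z)\big),\qquad
\tfrac13\le R^{-j}Z_j\le1 .
\end{equation}
Moreover, when $q=e^{-2\alpha/N}$ and $N\to\infty$,
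\begin{equation}\label{E_limit}
N^{-1}R^{-Ns}\,T(Na,Nb,Nc)\to\tfrac13Y_\alpha(a,b,c),\qquad
R^{-Nr}Z_{Nr}\to\tfrac13 .
\end{equation}
Here we read \eqref{E_ZT} as a formula in real variables. The convergence is
locally uniform, with all derivatives, where the legs and $r$ are positive.

\subsection{Cells}

View a patch as a wall system in a disk, and hence as a graph whose nodes are
the crossings and the ends of walls on the boundary. A chord between two
corners divides the disk into two \emph{halves}. A \emph{cut} for a half $H$
is a set of nodes that contains the ends of walls lying in $H$, and no other
ends. By planar duality, the geodesics between the two corners correspond to
the \emph{minimum} cuts, those with the fewest edges leaving them.

Suppose that $H\subset H'$, and that $X,X'$ are minimum cuts for $H,H'$. Since
the size of a cut is submodular,
\begin{equation}\label{E_sub}
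X\cap X'\text{ is a minimum cut for }H,\qquad
X\cup X'\text{ is a minimum cut for }H'.
\end{equation}
In particular, there are a least and a greatest minimum cut, $X^-(H)$ and
$X^+(H)$. The geodesics divide the faces in $X^+(H)-X^-(H)$ into
\emph{cells}: two faces lie in the same cell if no minimum cut separates them.
Write $C\to C'$ if every minimum cut containing the cell $C$ contains $C'$.
This is a partial order, and the minimum cuts are obtained by adding to
$X^-(H)$ a set of cells closed under $\to$ (see~\cite{PQ}).

\begin{lem}\label{L_common}
Let $H\subset H'$.
\begin{enumerate}[nolistsep,label=(\roman*)]
\item If $X,X'$ are minimum cuts for $H,H'$, then every face in $X-X'$ lies in
a cell common to $H$ and $H'$.
\item If $C$ is a common cell and $C\to C'$ for $H'$, then $C'$ is common.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{E_sub}, a face in $X-X'$ lies in a cell $C\subset X$ of $H$, and in
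a cell $C'$ of $H'$ disjoint from $X'$. If a minimum cut for $H'$ were to
split $C$, then so would its intersection with $X$, which is impossible. Hence
$C\subset C'$. Taking unions with $X'$ shows likewise that $C'\subset C$. For
(ii), the minimum cut $X^+(H)\cup X^-(H')$ contains $C$, and hence $C'$. Thus
$C'\subset X^+(H)-X^-(H')$, and (i) applies.
\end{proof}

A cell is a bigon whose two sides are distinct, meet only at their ends, and
are the only geodesics between these ends. We use the word for any such bigon.
A \emph{chain} is a bigon formed by placing cells and single edges end to end.
Its \emph{sign} is $-1$ to the number of its cells. The next lemma is an
instance of the inversion formula for heaps.

\begin{lem}\label{L_heap}
The signed weight of the chains of length $j$ is $1/Z_j$.
\end{lem}

\begin{proof}
Glue a chain to the right of a bigon. The pairs which produce a given bigon
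$B$ correspond to the sets of cells of $B$ whose right sides lie along the
right side of $B$. If $B$ has a face, then it has such a cell, namely an
extreme one for $\to$, and the signs cancel. Only the bigon with no face
remains.
\end{proof}

Finally, we need a fact about Boolean variables. A \emph{literal} is a
variable or its negation. Consider a finite system of implications between
literals, closed under contraposition. A \emph{cube} is a partial assignment
all of whose completions are solutions. Its sign is $-1$ to the number of
unassigned variables. The cubes form a complex of the kind studied by
Sageev~\cite{Sag}.

\begin{lem}\label{L_cube}
Suppose that the implications contain no directed cycle. Then the signs of the
cubes add up to $1$, and any two solutions are connected by changing one
variable at a time. If the values of some variables are prescribed, then the
sum is $1$ when a solution with these values exists, and $0$ otherwise.
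\end{lem}

\begin{proof}
Take a literal that is implied by no other. It can be made false in any
solution. Hence the cubes in which it is true cancel those in which it is
unassigned. The cubes in which it is false are those of the system on the
other variables, and we conclude by induction. For the last claim, assign all
literals implied by the prescribed ones, and apply the first claim to the
remaining variables.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Theorem~\ref{T_exact}]
Thicken each edge of $\Delta$ into a lens. A \emph{filling} consists of a
triangle with sides $\ell_\tri$ in each $\tri$ and a chain of length $\ell_e$
in each lens. Its sign is the product of the signs of the chains. It is
\emph{plain} if the chains have no cells. By Lemmas~\ref{L_polygon}
and~\ref{L_heap}, the signed weight of the fillings is $P(\ell)$, and the sum
converges absolutely. A filling draws a wall system $W$ on the sphere. We show
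that the non-reduced systems cancel, and that each reduced one is counted
once.

\medskip\noindent\emph{Step 1: lengths.}
In the cover, the triangles and lenses are glued along geodesic sides in the
pattern of a tree. Hence every finite subtree gives a patch, isometrically
embedded in the lift of $W$. The lifted edges of $\Delta$ are thus geodesics,
and $\ell(W)=\ell$. Moreover, no component of $W$ has rank $1$, since it would
lift to a component in the interior of such a patch.

\medskip\noindent\emph{Step 2: components of rank $2$.}
Each such component lies in an annulus with no marked point. Group these
components by the isotopy class of the annulus. We may enclose the groups in
disjoint annuli which contain no other walls.

A geodesic side visits each vertex at most once. So if a boundary curve of an
annulus enters and leaves a triangle or a lens by the same side, we can pull
it back without crossing a wall. Once this is done as often as possible, each
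annulus crosses the triangles and lenses in a cyclic sequence of rectangles,
say $m$ of each kind. The rectangles contain bigons and chains, respectively,
all of the same length $k$.

Replacing the contents of each annulus by $k$ parallel circles gives a filling
whose wall system is reduced. Conversely, starting from this filling, we may
put arbitrary bigons and chains of length $k$ in the rectangles. They are
attached at cut vertices, and so change no distance outside of them. These
choices have signed weight $(Z_kZ_k^{-1})^m=1$. Therefore $P(\ell)$ is the
signed weight of the fillings whose wall system is reduced.

\medskip\noindent\emph{Step 3: existence and finiteness.}
Fix a reduced $W$, and isotope $\Delta$ so that it meets $W$ as few times as
possible. No component of $W$ lies inside a triangle, so each triangle holds a
patch. If one of its sides were not a geodesic, we could redraw that edge
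inside the triangle with fewer intersections. Hence $W$ has a plain filling.
In particular, the legs of $\ell(W)$ are non-negative integers.

We claim that the ends of a lifted edge $\beta$ are joined by only finitely
many geodesics. Suppose that one of them uses an edge $e$, and that the
nearest triangle containing $e$ is separated from $\beta$ by many sides. Each
of these sides contains a vertex of the geodesic before $e$ and one after $e$.
By the pigeonhole principle, two of the sides are translates of each other and
contain the same pair of vertices $v\ne w$, in the same positions. Thus a
non-trivial deck transformation fixes $v$ and $w$.

The regions and the wall components of the cover form a tree, so this
transformation fixes each component between $v$ and $w$, along with two
regions adjacent to it. This forces the component to project to one of rank
$2$, and hence to a circle. The edges between $v$ and $w$ are therefore
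bridges, and $e$ lies on every side containing $v$ and $w$. This contradicts
the choice of the nearest triangle, and proves the claim.

Any two lifted edges, with all their geodesics, now lie in a finite patch. So
we may speak of their halves, minimum cuts and cells, and use
Lemma~\ref{L_common}.

\medskip\noindent\emph{Step 4: the signed count.}
A filling that produces $W$ is a drawing of $\Delta$ and its lenses on a fixed
copy of $W$, up to homeomorphisms that preserve $W$ and are isotopic to the
identity. Such a homeomorphism acts trivially on the lift of $W$. Indeed, it
preserves the order of parallel circles. It fixes three complementary disks,
and hence every edge, of any other component. On a lift of that component it
thus acts as a deck transformation commuting with a non-abelian free group.
Also, the order in which the lifted edges of $\Delta$ cross a wall is
determined by their endpoints. A filling is therefore the same thing as an
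admissible choice of the two geodesics bounding each lens.

We determine which choices are admissible. For each half $H$ of a lifted edge
and each of its cells $C$, introduce a literal $(H,C)$, meaning that $C$ lies
in the chosen minimum cut $X(H)$. Its negation is $(H^c,C)$. We identify
literals related by deck transformations, which leaves finitely many. Impose
the implications
\begin{align*}
(H,C)&\Rightarrow(H,C')&&\text{if $C\to C'$ for $H$ and $C\neq C'$},\\
(H,C)&\Rightarrow(H',C)&&\text{if $H\subsetneq H'$ and $C$ is a common cell}.
\end{align*}
The first kind says that each $X(H)$ is a minimum cut. By
Lemma~\ref{L_common}(i), the second kind then says that $X(H)\subset X(H')$
whenever $H\subset H'$.

There is no directed cycle. To see this, lift a cycle to a sequence of
implications from $(H,C)$ to $(\psi H,\psi C)$, where $\psi$ is a deck
transformation, and repeat it. By Lemma~\ref{L_common}(ii), every cell that
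occurs is a cell of $H$. So the cells $\psi^kC$, $k\ge0$, are finite in
number, and $\psi$ is the identity. All halves in the cycle are then equal,
contradicting that $\to$ is a partial order.

Every plain filling gives a solution. Suppose that a solution comes from a
plain filling, and that changing the variable of a cell $C$ of $\beta$ gives
another solution. No other lifted edge enters $C$ or runs between $\beta$ and
$C$, since one of the inclusions $X(H)\subset X(H')$ would fail after the
change. We can thus slide the edge across $C$, and the new solution also comes
from a plain filling. By Step~3 and Lemma~\ref{L_cube}, all solutions do.

For the same reason, the unassigned cells of a cube can be enclosed in the
lenses. Those of one edge are pairwise incomparable, so they form a chain, and
no cell is unassigned for two lifted edges. Conversely, any filling gives a
cube, as each edge may pass on either side of each cell in its lens. Hence the
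fillings that produce $W$ correspond to the cubes, with the same signs. By
Lemma~\ref{L_cube}, the signs add up to $1$.
\end{proof}

\section{Proof of main results}

We begin with the disk, which is also needed in the proof of
Theorem~\ref{T_main}.

\subsection{Five dimensions}

\begin{proof}[Proof of Theorem~\ref{T_five}]
Let $B(m,j)=\frac{j+1}{m+1}\binom{m+1}{(m-j)/2}$ be the number of non-negative
paths from $0$ to $j$ with $m$ steps, and put $c_j=q[j+1]/[j+3]$. Then
\begin{align*}
R^{-(m-j)/2}A(m,j)&=B(m,j)-c_jB(m,j+2)\\
&=B(m,j)\Big(1-c_j\,\frac{j+3}{j+1}\cdot\frac{m-j}{m+j+4}\Big).
\end{align*}
The first equality follows by induction from
$A(m+1,j)=A(m,j-1)+R_{j+1}A(m,j+1)$, using the identities
$R_{j+1}c_{j+1}=Rc_j$ and $R-R_{j+1}=R(c_j-c_{j-1})$.

If $j\sim Nr$ and $m\sim N^2t$, then the last bracket is asymptotic to
$(2/N)(r/t+\alpha\coth\alpha r-1/r)$. By Stirling's formula,
\[
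N^32^{-m}R^{-(m-j)/2}A(m,j)\to
\frac8{\sqrt{2\pi}}\,t^{-5/2}\big(r^2+t(\alpha r\coth\alpha r-1)\big)e^{-r^2/2t}.
\]
The bracket is at most $1-q+(2j+4)/m$, so for fixed $t$ the left side is
dominated by a Gaussian function of $j/N$. On the other hand, the transition
density of standard Brownian motion in $\HH^5_\alpha$ is (see~\cite{GN})
\[
h_t(r)=\frac{e^{-2\alpha^2t}}{(2\pi t)^{5/2}}\,
\frac{r^2+t(\alpha r\coth\alpha r-1)}{\sh^2r}\,e^{-r^2/2t}.
\]

Now suppose that $\mathcal L$ is non-crossing. We may assume that it is
finite, and then that it consists of the sides and diagonals of a triangulated
polygon with vertices $t_1<\dots<t_k<t_{k+1}=t_1+L$. In \eqref{E_polygon}, the
powers of $R$ multiply to a constant, and each length has a fixed parity. By
\eqref{E_bounds}, \eqref{E_limit} and dominated convergence, the rescaled
lengths satisfy a local limit theorem, with density proportional to
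\begin{equation}\label{E_density}
\prod_{i=1}^k\sh^2(r_i)\,h_{3(t_{i+1}-t_i)}(r_i)\ \prod_\tri Y_\alpha(r_\tri).
\end{equation}
By (F3), this is the law of the distances in $D$.

We turn to $\HH^5_\alpha$. Fix two points at distance $a$, and let a third
point be at distances $b$ and $c$ from them. Let $\theta$ be the angle
opposite to $b$. The volume element is proportional to
$\sh^4c\,\sin^3\theta\,dc\,d\theta$. By the law of cosines,
\[
\sh b\,db=\sh a\,\sh c\,\sin\theta\,d\theta,\qquad
(\sh a\,\sh c\,\sin\theta)^2=4\sh x\,\sh y\,\sh z\,\sh s .
\]
So the volume element is proportional to
\[
\frac{\sh^2b\,\sh^2c}{\sh^2a}\,Y_\alpha(a,b,c)\,db\,dc .
\]
Build the polygon by starting from one side, which has volume element
$\sh^4r\,dr$, and adding the triangles one at a time. The powers of $\sh$
cancel on the diagonals and leave $\sh^2$ on each side. Multiplying by the
heat kernels, we obtain \eqref{E_density} again.

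Finally, suppose that two chords cross. In $D$ their geodesics meet. So if
both have length at most $\eps$, then the four endpoints are within $2\eps$ of
each other. By the first part, applied to three sides of the quadrilateral,
this has probability $O(\eps^{15})$. For the loop $b$, both distances are at
most $\eps$ with probability of order $\eps^{10}$. Hence the laws differ.
\end{proof}

\subsection{Hubs}

From now on $\alpha>0$ is fixed. Two things separate Theorem~\ref{T_exact}
from Theorem~\ref{T_main}. Some reduced wall systems are not quadrangulations,
and a few quadrangulations might carry a large number of short triangulations.
We show that either defect requires a triangle that is nearly a tripod.

Consider a triangle with corners $u,v,w$, at which the legs are $x,y,z$. The
\emph{centre} of the side $uv$ is its point at distance $x$ from $u$. It is at
distance at least $z$ from $w$, and we call it an \emph{$\eta$-hub} if this
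distance is at most $z+\eta N$. Let $\rho_\eta(a,b,c)$ be the fraction of the
weight $T(a,b,c)$ carried by the triangles with an $\eta$-hub on some side.

\begin{lem}\label{L_rare}
Let $K\subset\RR^3$ be a compact set on which the legs are positive. Then
\[
\lim_{\eta\to0}\limsup_{N\to\infty}N^{-3}\sum_{(a,b,c)\in NK}\rho_\eta(a,b,c)=0,
\]
where the sum is over the triples with integer legs.
\end{lem}

\begin{proof}
Take a random patch with three sides of lengths $N^2+O(1)$, for each
admissible choice of their parities. As in Lemma~\ref{L_polygon}, cut off
three patches with a strict side. Given its side lengths, the triangle which
remains has law proportional to its weight. By \eqref{E_density}, each triple
in $NK$ of the right parity has probability at least a constant times
$N^{-3}$. By (F3) and compactness, it suffices to show that for three fixed
points $u,v,w$ of the curve $\xi$, almost surely no point of $D$ lies on a
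geodesic between each two of them.

Interior points are excluded by (F4), and $u,v,w$ themselves by
\eqref{E_density}. Let $t$ range over a compact interval on which $\xi_t$ is
strictly between $u$ and $v$. The triangles $u\xi_tw$ and $v\xi_tw$ do not
cross, and $Y_\alpha$ is at most a constant times the smallest leg. By
\eqref{E_density}, both legs at $\xi_t$ are smaller than $\eps$ with
probability $O(\eps^4)$. Moreover, $\xi$ is H\"older continuous with exponent
$1/3$, by Theorem~\ref{T_five} and Kolmogorov's criterion. A union bound over
$\eps^{-7/2}$ values of $t$ shows that the two legs never vanish together.
\end{proof}

We call a reduced wall system \emph{$\eta$-bad} if it has a plain filling in
which some triangle has an $\eta$-hub.

\begin{lem}\label{L_bad}
The $\eta$-bad systems with $\ell(W)=\ell$ have total weight at most
$27P(\ell)\sum_\tri\rho_\eta(\ell_\tri)$.
\end{lem}

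\begin{proof}
Fix a triangle $\tri=uvw$ and its side $uv$. Consider the fillings in which
the centre of this side is an $\eta$-hub, and in which the chain along $uv$
consists of a chain of length $x$ followed by one of length $y$. By
\eqref{E_bounds}, their signed weight is at most
\[
P(\ell)\,\rho_\eta(\ell_\tri)\,\frac{Z_{x+y}}{Z_xZ_y}
\le9P(\ell)\,\rho_\eta(\ell_\tri).
\]

We repeat the proof of Theorem~\ref{T_exact} for these fillings. A vertex
common to the sides $uv$ and $uw$ is at distance at most $x$ from $u$, and
likewise at $v$. So the centre is never strictly inside one of the rectangles
of Step~2, and that step is unchanged.

In Step~4, sort the fillings by the vertex of the cover that lies at the
centre. Whether it is an $\eta$-hub depends only on this vertex. The geodesics
through it are those between the leftmost and the rightmost such geodesic. So
passing through it amounts to prescribing some variables. By
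Lemma~\ref{L_cube}, each vertex contributes $0$ or $1$, and it contributes $1$
if it occurs in a plain filling. It remains to sum over the triangles and
their sides.
\end{proof}

A \emph{walk} is a sequence of lifted edges of $\Delta$ along a simple path in
the dual tree. Consecutive edges share a corner, which lies to the left or to
the right, and the walk \emph{turns} accordingly. A \emph{switch} is an edge
at which the direction of turning changes.

\begin{lem}\label{L_turn}
Let $\eta>0$, and let $\ell^0\in\Lambda$ have rationally independent
coordinates. There are a neighbourhood $U$ of $\ell^0$, a number $\delta>0$
and an integer $m$ with the following property. Consider a plain filling with
lengths in $NU$ and no $\eta$-hub. Let $\beta_0,\dots,\beta_m$ be a walk with
a switch, and let $v_i$ be a vertex of $\beta_i$. Then
$\sum_id(v_i,v_{i+1})>\delta N$.
\end{lem}

\begin{proof}
We divide all distances by $N$. Suppose that a step of length at most $\delta$
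goes from $uv$ to $uw$, between points at distances $r$ and $r'$ from $u$.
Then $|r-r'|\le\delta$, and $r+r'\le2x+\delta$ since $vw$ is a geodesic. The
centre of $uv$ is within $z+2|x-r|+2\delta$ of $w$. As it is not an
$\eta$-hub, we get $r\le x-\eta/3$ when $\delta$ is small.

If the lemma fails, take counterexamples with $\ell\to\ell^0$, $\delta\to0$
and $m\to\infty$. Reversing them if needed and passing to a limit, we obtain
an infinite walk with a switch, and a point on each of its edges. Consecutive
points are at the same distance $r\le x-\eta/3$ from their common corner. Each
point thus determines the next one, and the previous one.

Two of the points lie on the same edge of $\Delta$, crossed in the same
direction, at positions that differ by some $t$ with $|t|<\eta/3$. From these
two points on, the walk makes the same turns, since no centre ever separates
the positions. So the turns are eventually periodic, and the position moves by
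$t$ in each period. It follows that $t=0$. The whole walk is then periodic,
and a period contains a switch.

Measure positions from the left end of each edge. A left turn preserves the
position. A right turn adds the length of the new edge and subtracts that of
the old one. Hence $t=\sum\pm\ell^0_e$, summed over the switches in a period.
A switch at $e$ takes place between the two centres of $e$. Its sign depends
only on whether the centre of the triangle ahead is to the left or to the
right of the other one. This is unchanged by reversing the direction of
travel, so the sign depends only on $e$. By rational independence $t\ne0$, a
contradiction.
\end{proof}

\subsection{Geodesic triangulations}

\begin{proof}[Proof of Theorem~\ref{T_main}]
We may assume that $f$ is continuous with compact support. A \emph{tail} at
$i$ is a circle of $W$ that separates $i$ from the other marked points. Adding
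a tail adds $\one_i$ to $\ell(W)$. By Theorem~\ref{T_exact}, the reduced
systems without tails have weight
\[
P^\circ=\nabla_1\cdots\nabla_nP,\qquad\text{where}\quad
\nabla_iP(\ell)=P(\ell)-P(\ell-\one_i).
\]
Let $\mu_N$ give mass $N^{10-4n}P^\circ(\ell)$ to each point $\ell/N$.

\medskip\noindent\emph{Step 1: the limit of $\mu_N$.}
The powers of $R$ in $P$ cancel. The vectors with integer legs form a
sublattice of index $2^{2n-5}$ in $\ZZ^E$. So by \eqref{E_limit}, $\mu_N$
converges vaguely on $\Lambda$ to
\[
\mu(d\ell)=3^{n-2}\,2^{5-2n}\;
\partial_1\cdots\partial_n\prod_\tri Y_\alpha(\ell_\tri)\,d\ell .
\]

No mass accumulates on $\partial\Lambda$. To see this, consider the systems
without tails whose lengths are $O(N)$ and in which a given leg, at $i$ say,
is at most $\eps N$. Add up to $\eps N$ tails at $i$, and up to $N$ at each of
the other points. The resulting lengths take $O(\eps N^{3n-6})$ values, at
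which $P=O(\eps N^{2n-4})$ by \eqref{E_bounds}. Dividing by the number
$\eps N^n$ of choices, we find that the original systems have $\mu_N$-mass
$O(\eps)$. Hence $\mu_N\to\mu$ vaguely on $\RR^E$.

\medskip\noindent\emph{Step 2: tame systems.}
Let $\eps>0$. Choose a relatively compact open subset $O$ of $\Lambda$ with
$\mu(\supp f-O)<\eps$. An $\eta$-bad system remains $\eta$-bad when tails are
added. Add up to $N$ tails at each point, and apply Lemma~\ref{L_bad} and
\eqref{E_bounds}. This shows that the $\eta$-bad systems contribute at most a
constant times $N^{-3}\sum_{NK}\rho_\eta$ to $\mu_N(O)$, for a suitable
compact set $K$. By Lemma~\ref{L_rare}, we can fix $\eta$ so that this is less
than $\eps$ for all large $N$.

As $\mu$ is absolutely continuous, there is a finite union $U\subset O$ of
neighbourhoods given by Lemma~\ref{L_turn} with $\mu(\supp f-U)<2\eps$. We
choose common values of $\delta$ and $m>2|E|$ for them. Call a reduced system
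without tails \emph{tame} if its lengths are in $NU$ and it is not $\eta$-bad.
For large $N$, the other systems contribute at most $4\eps$ to
$\mu_N(\supp f)$.

A tame system is a quadrangulation with distinct marked vertices. Otherwise,
some simple closed curve disjoint from it would have at least two marked
points on each side. A lift of this curve stays in one region, and follows a
periodic walk with a switch. This contradicts Lemma~\ref{L_turn}.

Furthermore, in a tame system,
\begin{equation}\label{E_tame}
\text{an arc of length at most $LN$ crosses $\Delta$ at most
$m(2+L/\delta)$ times,}
\end{equation}
when drawn in minimal position. Indeed, a simple arc cannot turn $m$ times in
a row in the same direction, since it would spiral around a marked point and
be trapped. A geodesic between the ends of a lift visits the edges of its walk
in order. By Lemma~\ref{L_turn}, every $m$ steps cost more than $\delta N$.

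\medskip\noindent\emph{Step 3: passing to the Brownian map.}
Let $\nu_N$ give mass $N^{10-4n}g^k$ to each unrooted quadrangulation with $k$
faces and $n$ distinct labelled vertices. These have no symmetries, as
$n\ge3$, and by (F1) their number is asymptotic to
$(2\sqrt\pi)^{-1}12^kk^{n-7/2}$. So the distribution of the area under $\nu_N$
converges to the finite measure
\begin{equation}\label{E_area}
\frac1{2\sqrt\pi}\Big(\frac98\Big)^{n-5/2}
\sigma^{n-7/2}e^{-\alpha^4\sigma/2}\,d\sigma .
\end{equation}
Given $\sigma$, the marked quadrangulation converges to
$(M,\sigma^{1/4}d,p_1,\dots,p_n)$. Let $\nu$ denote the joint limit. We
normalize these measures and use the coupling of (F2). After composing with
small homeomorphisms, we may assume that the marked points do not depend on
$N$.

Let $X_N$ be the sum of $f(\ell(\tau)/N)$ over the triangulations $\tau$ of
type $\Delta$ of the quadrangulation. Let $X_N'$ be the same sum over the tame
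ones, and $X$ the sum of $f(\sigma^{1/4}\ell(\tau))$ for the limit. We average
all three over the two orientations, which does not change their integrals. An
isotopy class of connected wall systems with the marked points in different
regions is a marked quadrangulation together with a triangulation of type
$\Delta$. Hence
\[
\mu_N(f)-4\eps\|f\|_\infty\le\nu_N(X_N')\le\nu_N(X_N)\le\mu_N(f).
\]

By Lemma~\ref{L_cts}, $X\le\liminf X_N$, and so $\nu(X)\le\mu(f)$ by Fatou's
lemma. For the converse, fix one triangulation of the limit. Its rescaled
lengths remain bounded as $N\to\infty$. By \eqref{E_tame}, it crosses every
tame triangulation a bounded number of times. The tame triangulations thus lie
in a finite set that does not depend on $N$, and $\limsup X_N'\le X$. Also,
\eqref{E_tame} shows that $X_N'$ is bounded by a deterministic constant. The
reverse Fatou lemma gives $\nu(X)\ge\mu(f)-4\eps\|f\|_\infty$.

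We conclude that $\nu(X)=\mu(f)$. Dividing by the constant in \eqref{E_area}
gives the theorem, since
\[
2\sqrt\pi\,(8/9)^{n-5/2}\,3^{n-2}\,2^{5-2n}=\sqrt{8\pi}\,(2/3)^{n-3}.
\qedhere
\]
\end{proof}

\subsection{Shear coordinates}

\begin{proof}[Proof of Corollary~\ref{C_shear}]
Adding $r_i\one_i$ to $\ell$ adds $r_i$ to the legs at $i$, and does not
change the others. So each fibre of the projection $\Lambda\to V$ is an
orthant in the coordinates $r_1,\dots,r_n$. The product
$\prod_\tri Y_\alpha$ vanishes on the boundary of this orthant, and tends to
$(2\alpha)^{4-2n}$ as all $r_i\to\infty$. Its mixed derivative is non-negative
by Theorem~\ref{T_main}, and thus has integral $(2\alpha)^{4-2n}$ on every
fibre.

Apply Theorem~\ref{T_main} to a function of $\bar\ell$, and note that
\[
(2\alpha)^{4-2n}=\frac{2^{-5(n-2)/2}}{\Gamma(n/2-1)}
\int_0^\infty\sigma^{n/2-2}e^{-\alpha^4\sigma/2}\,d\sigma .
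\]
By uniqueness of Laplace transforms, for almost every $\sigma$ the points
$\sigma^{1/4}\bar\ell(\tau)$ have constant intensity, equal to
$\sigma^{-(2n-6)/4}$ times the constant in the statement. Rescaling by
$\sigma^{-1/4}$ completes the proof.
\end{proof}

\section{Related models}

When $g=0$, a patch is a plane tree, and $T=Z=1$. The proof of
Theorem~\ref{T_five} then compares the continuum random tree with a Brownian
loop in $\RR^3$. For chords with a common endpoint, this is the classical
identity between the Brownian excursion and the three-dimensional Bessel
bridge.

The cutting argument of Lemma~\ref{L_polygon} applies to any Boltzmann measure
on bipartite maps, with the orthogonal polynomials of~\cite{BG12}. We expect
that maps with large faces give the dimensions strictly between three and
five.

For trees, the two diagonals of a quadrilateral determine each other, given
the sides. In the Brownian disk we expect their relation to be random.
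Theorem~\ref{T_five} gives the law of either diagonal jointly with the four
sides. Finding the joint law of both seems to be the main step remaining
towards the law of all the distances between four points of the Brownian map.

\end{document}
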